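# Towers of closed locally symmetric manifolds with bounded rank and growing systole

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fujiwara constructed finite covers of a product of two genus-two surfaces with arbitrarily large systole and fundamental groups of rank at most 15. We lower 15 to the optimal value 8, and find the optimal value for every product of closed oriented hyperbolic surfaces. We then show that the phenomenon also occurs for irreducible manifolds. Suitable cocompact lattices in $\mathrm{SL}_n(\mathbb R)$, $n\ge4$, and in several other families of simple Lie groups, have descending chains of finite-index subgroups with bounded rank and systole growing like the logarithm of the index.

## 1. Introduction

Write $d(\Gamma)$ for the rank of a group $\Gamma$, that is, its minimal number of generators. A *tower* over a manifold $M$ is a sequence of connected finite covers $\cdots\to M_2\to M_1\to M$. For the manifolds considered here, the systole is twice the injectivity radius.

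### Previous results

Avramidi and Delzant [AD] proved that, for closed manifolds covered by a rank-one symmetric space of noncompact type, $d(\pi_1M)$ tends to infinity with the systole. Fujiwara [F] disproved their conjectured higher-rank analogue. For a genus-two surface $S$, he found covers of $S\times S$ with arbitrarily large systole and rank at most $15$, and such covers of $S^t$ with rank at most $11t-7$. The lemma in his appendix lowers $15$ to $11$. All these lattices are reducible.

In simple Lie groups of higher rank, every non-cocompact lattice has a 3-generated subgroup of finite index [SV]. The proof uses unipotent elements, and the quotients have injectivity radius zero. For cocompact lattices, the known upper bounds on the rank are sublinear in the volume [AGN, FMW]. Slutsky [Sl] proved the quantitative bound
$$d(\pi_1M)\le C\operatorname{vol}(M)\,R^{(1-r)/2}(\log R)^2$$
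for real rank $r$ and large injectivity radius $R$. I know of no earlier sequence of cocompact lattices in a simple Lie group with bounded rank and systole tending to infinity.

### New results

**Theorem A.** *Let $S_1,\dots,S_t$, $t\ge2$, be closed oriented hyperbolic surfaces of genera $g_1,\dots,g_t$. There is a tower $(M_j)$ over $S_1\times\dots\times S_t$ with*
$$\operatorname{sys}(M_j)\to\infty,\qquad d(\pi_1M_j)=2(g_1+\dots+g_t)\quad\text{for all }j.$$
*No connected finite cover of the product has smaller rank.*

Thus Fujiwara's bounds $15$ and $11t-7$ become $8$ and $4t$. Both are sharp, and the covers are nested.

**Theorem B.** *Let $X$ be the symmetric space of one of the following simple Lie groups:*

- *$\mathrm{SL}_n(\mathbb R)$ or $\mathrm{SL}_n(\mathbb C)$, with $n\ge4$;*
- *$\mathrm{SU}(r,s)$, with $r,s\ge2$;*
- *$\mathrm{SO}(r,s)$, with $r,s\ge2$ and $r+s\ge5$;*
- *$\mathrm{SO}_n(\mathbb C)$, with $n\ge5$.*

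*There are a closed manifold $M$ covered by $X$, a tower $(M_j)$ over $M$, and constants $c,C>0$ such that*
$$d(\pi_1M_j)\le C,\qquad \operatorname{sys}(M_j)\ge c\log\operatorname{vol}(M_j)\longrightarrow\infty .$$
*For $\mathrm{SO}(r,s)$ with $r+s$ odd, and for $\mathrm{SO}_n(\mathbb C)$ with $n$ odd, every closed manifold covered by $X$ has such a tower.*

Logarithmic growth is the fastest possible, because balls in $X$ have exponential volume. The groups $\pi_1M_j$ have cohomological dimension $\dim X$. So the conjecture of Avramidi and Delzant, as stated in [F, Conjecture 1.2], fails even for irreducible cocompact lattices with property (T).

I do not optimise $C$ in Theorem B, and I claim no growth rate in Theorem A.

### Method

Both proofs use Fujiwara's idea of taking fibre products over finite groups with few relators.

For Theorem B, we take two primes of a number field above the same rational prime $p$. We impose the condition that the two reductions of a lattice element modulo $p^j$ agree, under a chosen identification. This forces a large systole. For a suitable identification, the resulting group meets certain subgroups $\mathrm{Spin}_4$ in fibre products of bounded rank.

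We then show that congruence subgroups of two vector stabilisers generate a subgroup of finite index, and induct on the dimension. Working with vector stabilisers and strong approximation on quadrics goes back to Kneser [Kn] and Erovenko–Rapinchuk [ER].

## 2. Proof of Theorem A

Let
$$x=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad y=\begin{pmatrix}1&1\\0&1\end{pmatrix}.$$
These matrices generate $\mathrm{SL}_2(\mathbb Z)$. The following presentation is due to Campbell and Robertson [CR]. We include a derivation because we need prime-power moduli and fixed generators.

**Lemma 2.1.** *If $m$ is an odd power of $5$, then*
$$\mathrm{SL}_2(\mathbb Z/m)=\big\langle x,y\ \big|\ x^2=(xy)^3,\ \ (xy^4xy^{(m+1)/2})^2\,y^m\,x^{2(m-2)/3}=1\big\rangle .$$

*Proof.* Let $P$ be the presented group. Abelianising the relations gives $x=-3y$ and then $y=0$, so $P$ is perfect. The matrices satisfy the relations modulo $m$, because $xy^4xy^{(m+1)/2}$ has trace zero and $(m-2)/3$ is odd. Hence $P$ maps onto $\mathrm{SL}_2(\mathbb Z/m)$.

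The element $x^2$ is central in $P$. The group $\bar P=P/\langle x^2\rangle$ is generated by $y$ and $z=xyx$, and it satisfies $y^{-m}=(z^4y^{(m+1)/2})^2$. So $y^m$ commutes with $z^4$. Conjugating by $x$ shows that $z^m$ commutes with $y^4$.

Thus $y^m$ and $z^m$ centralise $L=\langle y^4,z^4\rangle$. As $m$ is odd, $L$ is normal in $\bar P$. In $\bar P/L$ we have $y^4=y^{2m+1}=1$, so $L=\bar P$. Therefore $y^m$ is central in $\bar P$.

Sunday [Su] proved that, for odd $m$,
$$\mathrm{SL}_2(\mathbb Z/m)/\{\pm1\}=\langle x,y\mid y^m=1,\ x^2=(xy)^3,\ (xy^4xy^{(m+1)/2})^2=1\rangle.$$
It follows that $\bar P/\langle y^m\rangle=\mathrm{SL}_2(\mathbb Z/m)/\{\pm1\}$. So the kernel of $P\to\mathrm{SL}_2(\mathbb Z/m)$ lies in the second centre of $P$, which equals the centre because $P$ is perfect. The kernel is therefore a quotient of the Schur multiplier of $\mathrm{SL}_2(\mathbb Z/m)$. This multiplier is trivial for odd $m$ [Be]. ∎

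For a surface group $A=\langle a_1,b_1,\dots,a_g,b_g\mid\prod[a_i,b_i]\rangle$ with $g\ge2$, define $\alpha:A\twoheadrightarrow\mathrm{SL}_2(\mathbb Z)$ by sending $a_1\mapsto x$, $a_2\mapsto y$, and the other generators to $1$. Write $A_i=\pi_1S_i$, and let $\alpha_i$ be this map for $A_i$.

**Lemma 2.2.** *If $m$ is an odd power of $5$, the group*
$$H=\{(u_i)\in A_1\times\dots\times A_t:\ \alpha_1(u_1)\equiv\dots\equiv\alpha_t(u_t)\pmod m\}$$
*is generated by $2\sum g_i$ elements.*

*Proof.* Let $L\le H$ be generated by:

- the two elements $(a_1,\dots,a_1)$ and $(a_2,\dots,a_2)$;
- the other $2g_i-2$ standard generators of each factor $A_i$;
- for each $i<t$, the two relators of Lemma 2.1, evaluated at $a_1,a_2\in A_i$.

There are $2+\sum(2g_i-2)+2(t-1)=2\sum g_i$ of these elements.

Since $L$ projects onto each $A_i$, the subgroup $L\cap A_i$ is normal in $A_i$. For $i<t$ it therefore contains the kernel of $\alpha_i \bmod m$, by Lemma 2.1. Any element of $H$ can be multiplied by an element of $L$ so that its last coordinate becomes trivial. Its other coordinates then lie in these kernels. Hence $L=H$. ∎

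Applying automorphisms to the factors does not change the rank of $H$. The next lemma lets us use this freedom to remove short elements.

**Lemma 2.3.** *Let $1\ne u\in A$, and let $N\le\operatorname{Aut}(A)$ have finite index. Then the set of integers $\{\operatorname{tr}\alpha(\phi(u)):\phi\in N\}$ is unbounded.*

*Proof.* We use the Schottky decomposition theorem. For a non-elementary representation of a closed surface group into $\mathrm{SL}_2(\mathbb C)$, there is a pants decomposition $\mathcal P$ such that each pants group maps isomorphically onto a Schottky group. This is [GKM, Part A], as corrected in [LF]. The exceptional $\mathrm{PSL}_2(\mathbb C)$-representations found in [LF] do not lift to $\mathrm{SL}_2(\mathbb C)$. Fix such a $\mathcal P$ for $\alpha$.

Choose $f\in N$ representing a high power of a pseudo-Anosov class, so that a curve of $\mathcal P$ and its image under $f$ fill the surface. Then the closed geodesic of $u$ or of $f^{-1}(u)$ crosses $\mathcal P$ transversally. We may assume this holds for $u$.

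Let $\ell_1,\dots,\ell_s,\ell_{s+1}=u\ell_1$ be the successive lifts of curves of $\mathcal P$ crossed by the axis of $u$. Let $\delta\in\operatorname{Aut}(A)$ represent the product of the Dehn twists about the curves of $\mathcal P$. Then $\delta^n(u)$ is conjugate to
$$c_1^n\cdots c_s^n\,u,$$
where $c_i$ is a suitably oriented generator of the stabiliser of $\ell_i$. Put $c_{s+1}=uc_1u^{-1}$.

The elements $c_i$ and $c_{i+1}$ lie in a common pants group and do not commute. So their images are loxodromic and have no common eigenline.

Let $\mu_i$ be the eigenvalue of $\alpha(c_i)$ with $|\mu_i|>1$. As $n\to\infty$, we have $\mu_i^{-n}\alpha(c_i)^n\to v_i\xi_i$. Here $v_i$ is an eigenvector for $\mu_i$, and $\xi_i$ is a linear form whose kernel is the other eigenline. Put $v_{s+1}=\alpha(u)v_1$, an eigenvector of $\alpha(c_{s+1})$. Then
$$(\mu_1\cdots\mu_s)^{-n}\operatorname{tr}\alpha(\delta^n(u))\longrightarrow\prod_{i=1}^s\xi_i(v_{i+1})\neq0 .$$
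Since $\delta^n\in N$ for infinitely many $n>0$, the lemma follows. ∎

*Proof of Theorem A.* Let $Y_i$ be the closure of $\{\alpha_i\phi:\phi\in\operatorname{Aut}A_i\}$ in the compact metrisable space $\operatorname{Hom}(A_i,\mathrm{SL}_2(\mathbb Z_5))$.

For $1\ne u\in A_i$, the function $\rho\mapsto\operatorname{tr}\rho(u)$ is nonconstant on every nonempty open subset of $Y_i$. Indeed, such a subset contains $\{\alpha_i\phi\phi_0:\phi\in N\}$ for some $\phi_0$, where $N$ is the stabiliser of $\alpha_i$ modulo a large power of $5$. This $N$ has finite index, so Lemma 2.3 applies to $\phi_0(u)$.

By Baire's theorem, there is $(\rho_i)\in\prod Y_i$ such that
$$\operatorname{tr}\rho_i(u)\ne\operatorname{tr}\rho_{i'}(u')\qquad\text{for all } i\ne i',\ \ u\in A_i\setminus\{1\},\ \ u'\in A_{i'}.\tag{1}$$
Define a descending chain of finite-index subgroups by
$$H_j=\{(u_i):\rho_1(u_1)\equiv\dots\equiv\rho_t(u_t)\pmod{5^{2j+1}}\}.$$
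Modulo $5^{2j+1}$, each $\rho_i$ equals $\alpha_i\phi_i$ for some automorphism $\phi_i$. So Lemma 2.2 gives $d(H_j)\le2\sum g_i$.

Fix $R$. Each $A_i$ has finitely many conjugacy classes of translation length at most $R$. For large $j$, the inequalities (1) for these classes persist modulo $5^{2j+1}$. Then $H_j$ has no nontrivial element whose coordinates all have translation length at most $R$. So the corresponding cover has systole greater than $R$.

Finally, the transfer shows that every finite-index subgroup $H\le\prod A_i$ satisfies $d(H)\ge b_1(H)\ge2\sum g_i$. ∎

## 3. The arithmetic setting

Let $k$ be a number field with a distinguished archimedean place $v_0$. Assume that $k$ has other archimedean places and that all of them are real. Let $E$ be $k$ or a quadratic field extension of $k$, and put $e=[E:k]$.

Let $V$ be an $n$-dimensional $E$-space with a nondegenerate form $h$, symmetric if $e=1$ and hermitian if $e=2$. Then $q(x)=h(x,x)$ is a quadratic form over $k$ in $en$ variables. Put
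$$G=\mathrm{Spin}(V)\ \text{ if } e=1,\qquad G=\mathrm{SU}(V)\ \text{ if }e=2 .$$
The determinant of $h$ is taken modulo squares if $e=1$, and modulo norms from $E$ if $e=2$.

Call $V$ *admissible* if $q$ is definite at every archimedean place other than $v_0$ and has Witt index at least $2e$ at $v_0$. Then $n\ge4$ and $q$ is anisotropic over $k$. In particular, all subspaces of $V$ are nondegenerate.

A *congruence subgroup* is a group $G(k)\cap K$, where $K$ is a compact open subgroup of the finite adelic group $G(\mathbb A_f)$. For admissible $V$, congruence subgroups are cocompact lattices in $G(k_{v_0})$, and so are finitely generated.

**Theorem 3.1.** *Let $V$ be admissible, with trivial determinant if $n=4$. Let $X$ be the symmetric space of $G(k_{v_0})$. Let $M$ be a closed manifold covered by $X$ whose deck group is commensurable with the image of a congruence subgroup. Then $M$ has a tower as in Theorem B.*

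*Deduction of Theorem B.* The following spaces are admissible, and they have trivial determinant when $n=4$. In the first two rows, $v_0$ is the place with $\sqrt2>0$. In the last row it is the complex place.

| $k$ | $E$ | $h$ | $G(k_{v_0})$ |
|---|---|---|---|
| $\mathbb Q(\sqrt2)$ | $k$ or $k(i)$ | $I_r\oplus(-\sqrt2)I_s$ | $\mathrm{Spin}(r,s)$ or $\mathrm{SU}(r,s)$ |
| $\mathbb Q(\sqrt2)$ | $k(\sqrt[4]2)$ | $I_n$ | $\mathrm{SL}_n(\mathbb R)$ |
| $\mathbb Q(\sqrt[3]2)$ | $k$ or $k(i)$ | $I_n$ | $\mathrm{Spin}_n(\mathbb C)$ or $\mathrm{SL}_n(\mathbb C)$ |

Now consider an orthogonal group from Theorem B in an odd number of variables. By Margulis's arithmeticity theorem and the classification of groups of type $B$, every lattice is commensurable with one coming from some $\mathrm{Spin}(V)$, where $V$ is definite at all archimedean places but one. If the lattice is cocompact, then $V$ is anisotropic. Since $n\ge5$, Hasse–Minkowski then gives a real place where $V$ is definite. So $V$ is admissible. ∎

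We use four standard facts.

**(SA)** *Strong approximation* [PR, Theorem 7.12]. Let $H$ be a simply connected semisimple $k$-group whose $k$-simple factors are all noncompact at $v_0$. Then $H(k)$ is dense in $H(\mathbb A_f)$. This applies to $\mathrm{Spin}(W)$ and $\mathrm{SU}(W)$ when $\dim W\ge3$ and $q|_W$ is isotropic at $v_0$.

**(HM)** *Hasse–Minkowski.* A nondegenerate quadratic form represents $\lambda\in k^\times$ if it does so at every place. In four or more variables, only the archimedean places matter.

**(SN)** *Spinor norms* [OM, 91:6 and 101:8]. Over each field, the kernel of the spinor norm on $\mathrm{SO}(W)$ is the image of $\mathrm{Spin}(W)$. Suppose $\dim W\ge3$. At a finite place the spinor norm is surjective. Over $k$, its image consists of the classes that are positive at the real places where $W$ is definite.

**(FR)** *Finite rank* [DDMS, Chapter 8]. The closed subgroups of a compact $p$-adic Lie group are topologically generated by a bounded number of elements.

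**Lemma 3.2.** *Let $V$ be admissible with $n\ge5$. There are $h$-orthogonal vectors $a,b$ with $q(a)=q(b)=\lambda\ne0$ such that $a^\perp$ and $b^\perp$ are admissible. If $n=5$, both can be taken to have trivial determinant.*

*Proof.* Consider the real places at which $h$ has a signature, that is, those where $E\otimes_k k_v$ is a field. Choose $\lambda\in k^\times$ whose sign at each such place occurs at least three times in that signature. For $n=5$, take $\lambda=\det h$, which has this property.

By (HM), there is $a$ with $q(a)=\lambda$. If $h$ has a signature at $v_0$, then $a^\perp$ is admissible by the choice of sign. Otherwise its Witt index at $v_0$ is $\lfloor e(n-1)/2\rfloor\ge2e$, so it is again admissible. Its determinant is $\det h/\lambda$.

By (HM) again, $a^\perp$ contains a vector $b$ with $q(b)=\lambda$. The spaces $a^\perp$ and $b^\perp$ are isometric. ∎

For such $a,b$, let $G_a$ and $G_b$ be their stabilisers in $G$, and let $G_{ab}=G_a\cap G_b$. These are the spin or special unitary groups of $a^\perp$, $b^\perp$ and $\{a,b\}^\perp$. Every $k$-subspace of $a^\perp$ of codimension at most $e$ is isotropic at $v_0$. So all three groups satisfy (SA).

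## 4. Generation by two stabilisers

The goal of this section is the following.

**Proposition 4.1.** *Let $V,a,b$ be as in Lemma 3.2. Let $\Lambda_a\le G_a(k)$ and $\Lambda_b\le G_b(k)$ be any congruence subgroups. Then $\langle\Lambda_a,\Lambda_b\rangle$ contains a congruence subgroup of $G(k)$.*

We need strong approximation on quadrics. In three variables there is a classical spinor obstruction, which an auxiliary place removes.

**Lemma 4.2.** *Let $(W,q)$ be a nondegenerate quadratic space over $k$ that is isotropic at $v_0$ and represents $\lambda\in k^\times$. Let $Z=\{q=\lambda\}$, and let $N\subset W$ be a lattice. For each finite place $v$, let $\Omega_v\subset Z(k_v)$ be nonempty and open, with $\Omega_v=Z(k_v)\cap N_v$ for almost all $v$. Assume one of the following:*

1. *$\dim W\ge4$.*
2. *$\dim W=3$, and there is a finite place $w\nmid2$ such that $\Omega_w=Z(k_w)\cap N_w$, the lattice $N_w$ has a unimodular orthogonal summand of rank two, and $\operatorname{ord}_w(\lambda\det W)$ is odd.*

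*Then some point of $Z(k)$ lies in every $\Omega_v$.*

*Proof.* Fix $y_1\in Z(k)$, and let $T=\mathrm{SO}(y_1^\perp)$. By Witt's theorem, choose $g_v\in\mathrm{SO}(W)(k_v)$ with $g_vy_1\in\Omega_v$, and with $g_v=1$ for almost all $v$. We may multiply each $g_v$ on the right by an element of $T(k_v)$.

It suffices to arrange that every $g_v$ has the same local spinor norm as a single element $\gamma\in\mathrm{SO}(W)(k)$. For then $g_v\gamma^{-1}$ lifts to $\mathrm{Spin}(W)(k_v)$, so the open set
$$\{x\in\mathrm{Spin}(W)(\mathbb A_f): x_v\gamma y_1\in\Omega_v\text{ for all }v\}$$
is nonempty. By (SA) it contains a rational point $x$, and $x\gamma y_1$ is the required point.

In case 1, the spinor norm is surjective on each $T(k_v)$, so we can take $\gamma=1$.

In case 2, put $k'=k(\sqrt{-\lambda\det W})$. This is a quadratic extension ramified at $w$. The plane $y_1^\perp$ is similar to the norm form of $k'/k$. So the spinor norms of $T(k_v)$ are exactly the local norms from $k'$.

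Let $s$ be an idele whose finite components represent the spinor norms of the $g_v$, and whose archimedean components are $1$. The unimodular summand of $N_w$ has a rotation whose spinor norm is a nonsquare unit. Such a unit is not a local norm at $w$. Multiplying $g_w$ on the left by this rotation preserves the condition $g_wy_1\in\Omega_w$.

By class field theory, $k^\times\operatorname{Nm}(\mathbb A_{k'}^\times)$ has index two in the ideles, and this modification changes the coset of $s$. We may therefore assume that $s=\mu\operatorname{Nm}(z)$ with $\mu\in k^\times$ and $z\in\mathbb A_{k'}^\times$.

At a real place where $W$ is definite we have $-\lambda\det W<0$, so $\mu>0$ there. By (SN), $\mu$ is the spinor norm of some $\gamma\in\mathrm{SO}(W)(k)$. Adjusting each $g_v$ by an element of $T(k_v)$ makes its spinor norm equal to $\mu$. ∎

*Proof of Proposition 4.1.* After shrinking $\Lambda_a$, we may assume that $\Lambda_a=G_a(k)\cap\prod_vK_{a,v}$ for compact open subgroups $K_{a,v}\le G_a(k_v)$. We do the same for $\Lambda_b$. We will find a nonempty open set $O\subset G(\mathbb A_f)$ such that
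$$G(k)\cap O\subset\Lambda_a\Lambda_b\Lambda_a.\tag{2}$$
This suffices, because by (SA) the left side contains a coset of a congruence subgroup.

**Step 1: transitivity.** Extend $a,b$ to an orthogonal basis of $V$, and let $\mathcal L$ be its $\mathcal O_E$-span. Let $K_v$ be the stabiliser of $\mathcal L_v$ in $G(k_v)$.

The quadrics $\{q=\lambda\}$ in $V$, $a^\perp$ and $b^\perp$ are homogeneous under $G$, $G_a$ and $G_b$, with connected stabilisers. In particular, the orbit maps are open on $k_v$-points. By Lang's theorem and Hensel's lemma, there is a finite set $\Sigma$ of finite places such that, for finite $v\notin\Sigma$:

- $v\nmid2$, and $(\mathcal L_v,q)$ is unimodular;
- $K_{a,v}=G_a(k_v)\cap K_v$ and $K_{b,v}=G_b(k_v)\cap K_v$;
- $K_v$, $K_{a,v}$ and $K_{b,v}$ act transitively on the points of their respective quadrics that lie in $\mathcal L_v$.

The groups $G_a(k)$ and $G_b(k)$ are transitive on the rational points of their quadrics. To see this, apply Witt's theorem, and then correct the determinant and (if $e=1$) the spinor norm by an isometry of $\{a,b\}^\perp$. The second correction is possible by (SN), since $a^\perp$, $b^\perp$ and $\{a,b\}^\perp$ are definite at the same places.

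**Step 2: local factorisation.** Let $P=\{x\in G:h(xa,b)=0\}$. The set $K_{b,v}K_{a,v}$ is open in $P(k_v)$. Indeed, suppose $x\in P(k_v)$ is near $x_bx_a\in K_{b,v}K_{a,v}$. Then $xa=x'a$ for some $x'\in G_b(k_v)$ near $x_b$, and $x'^{-1}x\in G_a(k_v)$ is near $x_a$. For $v\notin\Sigma$, Step 1 gives
$$K_{b,v}K_{a,v}=P(k_v)\cap K_v.\tag{3}$$

For $g\in G(k_v)$, let $W_g=\{a,ga\}^\perp$, let $Z_g$ be the quadric $\{q=\lambda\}$ in $W_g$, and put
$$\Omega_v(g)=\{ub:\ u\in K_{a,v},\ u^{-1}g\in K_{b,v}K_{a,v}\}.$$
For $u\in G_a$, the conditions $ub\in Z_g$ and $u^{-1}g\in P$ are equivalent. Since $u\mapsto ub$ is open, $\Omega_v(g)$ is an open subset of $Z_g(k_v)$. It is nonempty exactly when $g\in K_{a,v}K_{b,v}K_{a,v}$.

Now let $v\notin\Sigma$ and $g\in K_v$. By (3) and Step 1,
$$\Omega_v(g)=Z_g(k_v)\cap\mathcal L_v.$$
The lattice $\mathcal L_v\cap a^\perp$ is unimodular of rank $e(n-1)$. As a module, $\mathcal L_v\cap W_g$ is a direct summand of it, of corank at most $e$. So the reduction of $q$ on $\mathcal L_v\cap W_g$ has rank at least $e(n-3)\ge2$.

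Hence $\mathcal L_v\cap W_g$ has a unimodular orthogonal summand of rank two. Such a summand represents every unit, including $\lambda$. Thus $\Omega_v(g)\ne\emptyset$, and
$$K_v=K_{a,v}K_{b,v}K_{a,v}\qquad(v\notin\Sigma).\tag{4}$$

**Step 3: the set $O$.** By (4), the multiplication map $G_a\times G_b\times G_a\to G$ is dominant. So it is submersive on a nonempty Zariski-open set. That set meets $K_{a,v}\times K_{b,v}\times K_{a,v}$ for every $v$. For $v\in\Sigma$ we may therefore choose a nonempty open set $O_v\subset K_{a,v}K_{b,v}K_{a,v}$.

For $v\notin\Sigma$, put $O_v=K_v$, with one exception. If $e=1$ and $n=5$, choose one place $w\notin\Sigma$ and put
$$O_w=\{g\in K_w:\operatorname{ord}_w(\lambda^2-h(a,ga)^2)=1\}.$$
This open set is nonempty. The lattice $\mathcal L_w\cap a^\perp$ contains a hyperbolic plane, so it represents every integer of $k_w$. Given a uniformiser $\varpi$, it therefore contains a vector $c$ with $q((1+\varpi)a+c)=\lambda$. By Step 1, $(1+\varpi)a+c=ga$ for some $g\in K_w$, and this $g$ lies in $O_w$.

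Set $O=\prod_vO_v$.

**Step 4: global factorisation.** Let $g\in G(k)\cap O$. Then every $\Omega_v(g)$ is nonempty. The space $W_g$ is isotropic at $v_0$. At the other archimedean places it is definite with the sign of $\lambda$. So it represents $\lambda$ over $k$, by (HM).

We have $\dim_kW_g\ge e(n-2)$, which is at least $4$ unless $e=1$ and $n=5$. In that case, $\lambda^2-h(a,ga)^2$ is the Gram determinant of $a,ga$. So $\dim W_g=3$ and $\operatorname{ord}_w(\lambda\det W_g)$ is odd. In all cases, Lemma 4.2 with $N=\mathcal L\cap W_g$ gives $y\in Z_g(k)$ lying in every $\Omega_v(g)$.

Choose $u_1\in G_a(k)$ with $u_1b=y$. For each $v$, consider
$$\{z\in G_{ab}(k_v):\ u_1z\in K_{a,v},\ \ (u_1z)^{-1}g\in K_{b,v}K_{a,v}\}.$$
This set is nonempty because $y\in\Omega_v(g)$. It is open because $(u_1z)^{-1}g$ always lies in $P$. By (3), it equals $G_{ab}(k_v)\cap K_v$ for almost all $v$. So (SA) for $G_{ab}$ gives $u\in\Lambda_a$ such that $x=u^{-1}g$ lies in $K_{b,v}K_{a,v}$ for all $v$.

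Choose $u_2\in G_b(k)$ with $u_2a=xa$. The sets
$$\{z\in G_{ab}(k_v):\ u_2z\in K_{b,v},\ \ (u_2z)^{-1}x\in K_{a,v}\}$$
are likewise nonempty, open, and equal to $G_{ab}(k_v)\cap K_v$ for almost all $v$. A second application of (SA) gives $x\in\Lambda_b\Lambda_a$. This proves (2). ∎

## 5. Proof of Theorem 3.1

### 5.1. Good isomorphisms

Fix embeddings $\sigma_0,\sigma_1:k\to\overline{\mathbb Q}\subset\mathbb C$, where $\sigma_0$ induces $v_0$ and $\sigma_1$ induces another place. Let $G^{\sigma_i}$ be the group over $\overline{\mathbb Q}$ obtained from $G$ via $\sigma_i$. Let $\theta:G^{\sigma_0}\to G^{\sigma_1}$ be an isomorphism.

Let $F\subset\overline{\mathbb Q}$ be a number field that contains both fields $\sigma_i(k)$ and over which $\theta$ is defined. Let $\iota:F\to\mathbb Q_p$ be an embedding with $p$ odd. Such embeddings exist, since infinitely many primes split completely in $F$.

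The distinct embeddings $\iota\sigma_0,\iota\sigma_1$ define distinct places $\mathfrak p_0,\mathfrak p_1$ of $k$, both with completion $\mathbb Q_p$. The map $\theta$ induces an isomorphism $G(k_{\mathfrak p_0})\to G(k_{\mathfrak p_1})$. Denote its graph by
$$C_\theta\subset G_*:=G(k_{\mathfrak p_0})\times G(k_{\mathfrak p_1}).$$

Fix a compact open subgroup $K'$ of the finite adelic group away from $\mathfrak p_0,\mathfrak p_1$. For a compact open subgroup $U\le G_*$, put
$$\Gamma(U)=G(k)\cap(U\times K').$$

**Definition.** The isomorphism $\theta$ is *good at $\iota$* if there is a descending chain of compact open subgroups $U_j\le G_*$ with
$$\bigcap_jU_j\subset C_\theta\qquad\text{and}\qquad\sup_jd(\Gamma(U_j))<\infty .$$
It is *good* if, for some $F$ as above, it is good at every embedding $\iota:F\to\mathbb Q_p$ with $p$ odd.

We may always enlarge $F$. By Schreier's formula, bounded rank is preserved on passing to subgroups or overgroups of bounded index. So the definition does not depend on $K'$.

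Part (a) of the next lemma is a standard reduction, used for example in [LS].

**Lemma 5.1.** *Fix a compact open subgroup $U_0\le G_*$.*

*(a) There is a constant $C_0$ with the following property. If $U\le U_0$ is open and $\Delta\le\Gamma(U)$ contains a congruence subgroup, then $d(\Gamma(U))\le d(\Delta)+C_0$.*

*(b) If $\theta$ is good at $\iota$, then $d(\Gamma(U))$ is bounded over all open subgroups $U$ with $C_\theta\cap U_0\le U\le U_0$.*

*(c) Composing a good isomorphism with an inner automorphism gives a good isomorphism.*

*Proof.* (a) The group $\Delta$ contains $G(k)\cap J$ for some open normal subgroup $J$ of $U\times K'$. By (SA),
$$\Gamma(U)/(G(k)\cap J)\cong(U\times K')/J.$$
By (FR), $U$ has boundedly many topological generators. The group $K'$ is topologically finitely generated, since the image of $\Gamma(U_0)$ is dense in it. So this finite quotient has bounded rank. Lifts of its generators, together with $\Delta$, generate $\Gamma(U)$.

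(b) Let $(U'_j)_{j\ge1}$ be a chain as in the definition. We have $[U'_j:U'_j\cap U_0]\le[U'_1:U'_1\cap U_0]$, so the groups $\Gamma(U'_j\cap U_0)$ have bounded rank. Given $U$, compactness shows that $U'_j\cap U_0\subset U$ for large $j$. Now apply (a) with $\Delta=\Gamma(U'_j\cap U_0)$.

(c) After enlarging $F$, the new graph is $gC_\theta g^{-1}$ for some $g\in G_*$. For each $U$, (SA) gives $\gamma\in G(k)\cap(gU\times K')$. Then $\Gamma(gUg^{-1})=\gamma\Gamma(U)\gamma^{-1}$. So conjugating the chain by $g$ does not change the ranks. ∎

We will use the following *standard chain*. Choose a torsion-free compact open subgroup $J_0\le G(k_{\mathfrak p_0})$ and a $J_0$-invariant $\mathbb Z_p$-lattice $\mathfrak l$ in the Lie algebra. Let $J_j$ be the kernel of the action of $J_0$ on $\mathfrak l/p^j\mathfrak l$. Since the centre of $G$ is finite, $\bigcap J_j=1$. For $j\ge0$, put
$$U_j=\{(g,\theta(g')):\ g,g'\in J_0,\ g^{-1}g'\in J_j\}.\tag{5}$$
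Then $\bigcap U_j=C_\theta\cap U_0$ and $[U_0:U_j]\le p^{j(\dim G)^2}$.

**Lemma 5.2.** *Let $V,a,b$ be as in Lemma 3.2. Suppose that $\theta$ restricts to good isomorphisms $G_a^{\sigma_0}\to G_a^{\sigma_1}$ and $G_b^{\sigma_0}\to G_b^{\sigma_1}$. Then $\theta$ is good.*

*Proof.* Take $F$ large enough for $\theta$ and both restrictions, and consider the chain (5). Apply Lemma 5.1(b) to $G_a$ and to $G_b$. It shows that the congruence subgroups $\Gamma(U_j)\cap G_a(k)$ and $\Gamma(U_j)\cap G_b(k)$ have rank bounded independently of $j$.

By Proposition 4.1, the subgroup of $\Gamma(U_j)$ that they generate contains a congruence subgroup of $G(k)$. Lemma 5.1(a) now bounds $d(\Gamma(U_j))$. ∎

### 5.2. Existence of good isomorphisms

**Proposition 5.3.** *For every $V$ as in Theorem 3.1, there is a good isomorphism.*

*Proof.* We prove a more precise statement in each of five cases.

**Case 1: $e=1$, $n=4$, trivial determinant.** Here $G=L\times L'$, where both factors are norm-one groups of a quaternion algebra over $k$ that splits at $v_0$. Call $\theta$ *crossed* if it maps $L^{\sigma_0}$ to $L'^{\sigma_1}$ and $L'^{\sigma_0}$ to $L^{\sigma_1}$. We claim that every crossed isomorphism is good.

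Take $F$ large enough to split these four groups. Then $L_*\cong\mathrm{SL}_2(\mathbb Q_p)^2$. Inside $G_*=L_*\times L'_*$, the subgroup $C_\theta$ is the graph of the isomorphism
$$L_*\to L'_*,\qquad(l_0,l_1)\mapsto(\theta^{-1}(l_1),\theta(l_0)).$$
Use this isomorphism to identify $L'_*$ with $\mathrm{SL}_2(\mathbb Q_p)^2$ as well.

Take $K'$ to be a product over the two factors. Let $A\le L(k)$ and $B\le L'(k)$ be the congruence subgroups determined by $\mathrm{SL}_2(\mathbb Z_p)^2$. By (SA), both map onto $Q_j=\mathrm{SL}_2(\mathbb Z/p^j)^2$.

Let $U'_j\le L_*\times L'_*$ consist of the pairs of elements of $\mathrm{SL}_2(\mathbb Z_p)^2$ with the same image in $Q_j$. Then $\bigcap U'_j\subset C_\theta$, and $\Gamma(U'_j)$ is the fibre product $A\times_{Q_j}B$.

We now argue as in [F]. By Sunday's presentation, $Q_j$ has a presentation whose numbers of generators and relators are bounded independently of $j$. By Tietze transformations, $\ker(A\to Q_j)$ has boundedly many normal generators. These, together with lifts of generating sets of $A$ and of $B$, generate the fibre product. So $\theta$ is good.

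**Case 2: $e=1$, $n=5$.** We claim that every isomorphism is good.

Take $a,b$ from Lemma 3.2. By rescaling an orthogonal basis, choose an isometry $\tau:V^{\sigma_0}\to V^{\sigma_1}$ that preserves the line through $a$ and the line through $b$. The induced isomorphism $\theta$ restricts to $G_a$ and to $G_b$, and these groups are as in Case 1.

A reflection interchanges the two simple factors of $\mathrm{Spin}_4$. So composing $\tau$ with the reflection in $b$ changes whether the restriction to $G_a$ is crossed, and leaves the restriction to $G_b$ unchanged. The same holds with $a$ and $b$ exchanged. We can therefore make both restrictions crossed.

By Lemma 5.2, the resulting $\theta$ is good. Since $\mathrm{Spin}_5$ has no outer automorphisms, Lemma 5.1(c) gives the claim.

**Case 3: $e=1$, $n\ge6$.** We claim that every isomorphism induced by an isometry is good.

After composing with an inner automorphism, we may assume that the isometry preserves the lines through $a$ and $b$. Its restrictions to $G_a$ and $G_b$ are then induced by isometries. They are good by induction on $n$, starting from Case 2. Lemmas 5.2 and 5.1(c) give the claim.

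For $n=6$, every isomorphism is induced by an isometry, so every isomorphism is good.

**Case 4: $e=2$, $n=4$, trivial determinant.** We claim that every isomorphism is good.

The exceptional isomorphism $A_3=D_3$ gives $\mathrm{SU}(V)\cong\mathrm{Spin}(V')$ over $k$, for a six-dimensional quadratic space $V'$ [KMRT, §15.D]. Explicitly, since the determinant is trivial, the Hodge star on $\bigwedge_E^2V$ can be normalised to a semilinear involution, and $V'$ is its fixed space.

This group is compact at the archimedean places other than $v_0$ and has rank at least two at $v_0$. So $V'$ is admissible, and Case 3 applies.

**Case 5: $e=2$, $n\ge5$.** We claim that every isomorphism is good.

An orthogonal basis beginning with $a,b$ identifies each $G^{\sigma_i}$ with $\mathrm{SL}_n$. Under this identification, $G_a$ and $G_b$ are the block subgroups $\mathrm{SL}_{n-1}$ omitting the first and the second coordinate, respectively.

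Up to an inner automorphism, any $\theta$ is the identity or the inverse transpose. Both preserve these two subgroups. The claim follows by induction from Case 4, using Lemmas 5.2 and 5.1(c). ∎

### 5.3. The systole

Choose a good $\theta$, a corresponding field $F$, and an embedding $\iota$. Put $\Gamma_j=\Gamma(U_j)$ for the standard chain (5). These groups form a descending chain of torsion-free cocompact lattices. By Lemma 5.1(b) and the index bound after (5),
$$\sup_jd(\Gamma_j)<\infty,\qquad[\Gamma_0:\Gamma_j]\le p^{j(\dim G)^2}.\tag{6}$$

Let $1\ne\gamma\in\Gamma_j$ have translation length $\ell$ on $X$. Let $\chi$ be the characteristic polynomial of $\operatorname{Ad}\gamma$. Its coefficients lie in $\mathcal O_k$, because $\gamma$ lies in a compact group at every finite place. By (5),
$$\iota\sigma_0(\chi)\equiv\iota\sigma_1(\chi)\pmod{p^j}.\tag{7}$$

At the archimedean places other than $v_0$, the roots of $\chi$ have modulus one. At $v_0$ they have modulus at most $\exp(C_1\ell)$, where $C_1$ depends only on $X$.

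Suppose that $\sigma_0(\chi)=\sigma_1(\chi)$. Then the roots have modulus one at every archimedean place, so they are roots of unity by Kronecker's theorem. The element $\gamma$ is semisimple, since it lies in a compact real Lie group. So it has finite order, which is impossible.

Hence some coefficient $\beta$ of $\chi$ gives a nonzero algebraic integer $z=\sigma_0(\beta)-\sigma_1(\beta)\in F$. By (7), $p^j$ divides $\operatorname{Nm}_{F/\mathbb Q}(z)$. Every conjugate of $z$ is a difference of two conjugates of $\beta$, and these are bounded by the root estimates above. Therefore
$$p^j\le|\operatorname{Nm}_{F/\mathbb Q}(z)|\le C_2\exp(C_3\ell),$$
with $C_2,C_3$ independent of $j$ and $\gamma$. It follows that
$$\operatorname{sys}(\Gamma_j\backslash X)\ge\frac{j\log p-\log C_2}{C_3}.\tag{8}$$

Finally, let $M$ be as in Theorem 3.1. The torsion-free group $\Gamma_0$ acts faithfully on $X$. Put
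$$M_j=(\pi_1M\cap\Gamma_j)\backslash X.$$
The index of $\pi_1M\cap\Gamma_j$ in $\Gamma_j$ is at most $[\Gamma_0:\pi_1M\cap\Gamma_0]$. By (6), the ranks $d(\pi_1M_j)$ are bounded and $\log\operatorname{vol}(M_j)=O(j)$. By (8), $\operatorname{sys}(M_j)$ grows at least linearly in $j$, so the volumes also tend to infinity. Discarding finitely many initial terms proves Theorem 3.1, and with it Theorem B. ∎
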